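\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Spectral gaps of the Dirac operator in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take a spin manifold which is large, in the sense that it admits a strongly contracting map of degree one onto the unit sphere. In odd dimensions the argument of Vafa and Witten shows that all gaps in its Dirac spectrum are short. We determine whether the same is true in even dimensions. For $n\equiv2\pmod4$ it is true, because of charge conjugation, and we obtain the optimal constant and a lower bound for the local density of states at every energy. For $n\equiv0\pmod4$ it fails in every conformal class on every closed spin manifold. In particular, the Dirac spectrum of every periodic metric on $\R^n$ is the whole real line if and only if $n$ is not divisible by four.
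\end{abstract}

\section{Introduction}

Let $M$ be a connected complete Riemannian spin manifold of dimension $n\ge2$, and let $D$ be its Dirac operator. In Euclidean space the spectrum of $D$ is the whole real line. We ask whether this is a consequence of size alone: does a large manifold have only short spectral gaps, whatever its local geometry?

Suppose that $M$ is closed and that $f:M\to\mathbb{S}^n$ is a map of nonzero degree onto the unit sphere, with $|df|\le\ell$. The method of Vafa and Witten \cite{VW}, as developed by Atiyah \cite{At} and Gromov \cite{Gr}, gives two results.
\begin{itemize}
\item In any dimension $D$ has an eigenvalue of modulus at most $C_n\ell$. The optimal constant is $n/2$, see \cite{Bar} and the earlier papers \cite{Baum,He}.
\item If $n$ is odd, then \emph{every} interval of length $C_n\ell$ contains an eigenvalue. The noncompact counterpart, absence of gaps on large odd-dimensional open manifolds, can be found in \cite{Roe,Gr}.
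\end{itemize}

The second result rests on an integer spectral flow which vanishes in even dimensions. If arbitrary gauge fields are allowed, the result itself is false there, as Landau levels show. For the untwisted operator the even-dimensional problem has, as far as we know, remained undecided, even for periodic metrics on $\R^n$. The following partial results are available.

The spectrum is known to be maximal under asymptotic assumptions on curvature, see for example \cite{CG}. Camporesi and Pedon \cite{CP} showed that the only noncompact symmetric spaces of rank one with a Dirac gap are the complex hyperbolic spaces of even complex dimension. For the flat plane with a random scalar potential, Nomura, Koshino and Ryu \cite{NKR} argued that Kramers pairs exchange partners when the boundary conditions are twisted. This is the mechanism of Fu and Kane \cite{FK}, which has rigorous versions in the theory of topological insulators \cite{DS,GT}. Finally, Goette \cite{Go} used a mod 2 index in a Vafa--Witten estimate of the lowest eigenvalue.

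We show that the answer depends on $n$ modulo four. The positive part combines the twisting of Vafa and Witten with the exchange of partners just mentioned. The negative part uses conformal factors without mirror symmetry to generate an effective mass.

\section{Main results}

Let $\mathcal E$ be a real Euclidean vector bundle of odd rank over $M$ with a metric connection, and let $V$ be a smooth symmetric endomorphism of $\mathcal E$. Put
\begin{equation}\label{H}
H:=D_{\mathcal E}+V,
\end{equation}
where $D_{\mathcal E}$ is the twisted Dirac operator. The basic case is $H=D$. The operator $H$ is essentially self-adjoint on smooth compactly supported sections, and $e^{itH}$ has unit propagation speed \cite{Ch}.

We call a smooth map $f:M\to\mathbb{S}^n$ \emph{admissible} if it is constant outside a compact set and has odd degree. For such a map we write
\[
\ell:=\sup|df|,\qquad\Omega:=\{x\in M:\ df_x\ne0\},
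\]
where $|df|$ is the operator norm. The local density of states is the measure
\begin{equation}\label{mu}
\mu_\Omega(I):=\operatorname{Tr}\bigl(\one_\Omega\,\one_I(H)\,\one_\Omega\bigr),\qquad I\subset\R.
\end{equation}

\begin{theorem}\label{thmA}
Let $n\equiv2\pmod4$ and let $f$ be admissible.
\begin{itemize}
\item[\rm(a)] If $M$ is closed, then every closed interval of length $n\ell$ contains an eigenvalue of $H$.
\item[\rm(b)] Whether or not $M$ is closed, every closed interval $I$ of length $3n\ell$ satisfies
\begin{equation}\label{local}
\mu_\Omega(I)\ge2^{-n/2-1}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{theorem}\label{thmB}
Let $n\equiv0\pmod4$. There are constants $\delta>0$ and $K>1$, depending only on $n$, with the following property. For every closed spin $n$-manifold $(M,g)$ and every sufficiently large $r$ there is a smooth metric $\tilde g$, conformal to $g$, such that
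\begin{equation}\label{bilip}
r^2g\le\tilde g\le Kr^2g
\end{equation}
and the Dirac operator of $\tilde g$, on $M$ and on every covering of $M$, has no spectrum in $[1-\delta,1+\delta]$.
\end{theorem}

Some comments on these statements are in order.

\begin{itemize}
\item The constant in Theorem \ref{thmA}(a) is optimal. For the identity map of the round sphere we have $\ell=1$, and $(-n/2,n/2)$ is a gap.

\item Every closed $M$ has an admissible map, obtained by collapsing the complement of a ball. So for $n\equiv2\pmod4$ the gaps are bounded uniformly in the bundle $\mathcal E$, its connection and the potential.

\item The assumption of odd rank cannot be dropped. A complex line bundle of constant curvature $b>0$ over a flat 2-torus, viewed as a real bundle of rank two, gives the eigenvalues $\pm\sqrt{2bk}$, $k=0,1,\ldots$. We do not know whether odd degree can be replaced by nonzero degree.

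\item In Theorem \ref{thmB} a fixed map of degree one has $\ell=O(1/r)$ with respect to $\tilde g$, while the gap stays the same. Thus the gap estimate of Theorem \ref{thmA}(a) fails on every $M$, with any constant in place of $n$.

\item Theorem \ref{thmA}(b) implies that every Cartan--Hadamard manifold of dimension $n\equiv2\pmod4$ has Dirac spectrum $\R$. This explains why the exceptions in \cite{CP} occur only in even complex dimension.
\end{itemize}

Sections \ref{s3}--\ref{s5} are devoted to Theorem \ref{thmA} and Sections \ref{s6}--\ref{s8} to Theorem \ref{thmB}. Section \ref{s9} contains the applications to periodic metrics and to eigenvalue counting.

\section{Deformation argument I: preliminaries}\label{s3}

We refer to \cite{LM} for Clifford algebras and the index theorem. Let $n$ be even and let $\Sigma$ be the irreducible complex Clifford module of $\R^n$. It is unique and has dimension $2^{n/2}$. Clifford multiplication $c(x)$ is skew-Hermitian, and $c(x)^2=-|x|^2$. The chirality operator
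\[
\gamma:=i^{n/2}c(e_1)\cdots c(e_n)
\]
is a Hermitian involution which anticommutes with every $c(x)$.

By uniqueness, $\Sigma$ is isomorphic to its complex conjugate. Hence there is an antiunitary map $\mathrm C:\Sigma\to\Sigma$, called charge conjugation, such that
\begin{equation}\label{C}
\mathrm C\,c(x)=c(x)\,\mathrm C,\qquad\mathrm C\gamma=(-1)^{n/2}\gamma\,\mathrm C.
\end{equation}
The second identity follows from the first and antilinearity. Both $\gamma$ and $\mathrm C$ define parallel maps of the spinor bundle $S$.

Until the end of Section \ref{s4} we assume that $n\equiv2\pmod4$ and that $M$ is closed. For $y=(y_0,y')\in\R\times\R^n$ put $\Gamma(y):=y_0\gamma+ic(y')$. This matrix is Hermitian, and
\begin{equation}\label{Gamma}
\Gamma(y)^2=|y|^2,\qquad\mathrm C\,\Gamma(y)=-\Gamma(y)\,\mathrm C.
\end{equation}
The $+1$ eigenspaces of $\Gamma(y)$, $|y|=1$, form the Bott bundle $\mathcal B\to\mathbb{S}^n$, for which $\int_{\mathbb{S}^n}\operatorname{ch}\mathcal B=\pm1$.

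We work with sections of $(S\otimes_\R\mathcal E)\otimes\Sigma$, where the last factor is a trivial bundle. Let $F:=\Gamma\circ f$ act on this last factor. For $s,t\in[0,1]$ define
\begin{equation}\label{A}
A(s,t):=(D_{\mathcal E}+sV)\otimes1+tB,\qquad
B:=\frac12\sum_{j=1}^nc(e_j)\otimes F\,\partial_{e_j}F,
\end{equation}
where $e_j$ is a local orthonormal frame. Since $F^2=1$, the matrix $F\partial_{e_j}F$ is skew-Hermitian, and its norm is $|\partial_{e_j}f|$. So $B$ is Hermitian and satisfies the pointwise bound
\begin{equation}\label{B}
|B|\le\beta\,\one_\Omega,\qquad\beta:=n\ell/2.
\end{equation}
Furthermore, $B=\frac12F[A(s,0),F]$, which gives
\begin{equation}\label{A1}
A(s,1)=\tfrac12\bigl(A(s,0)+FA(s,0)F\bigr).
\end{equation}

\begin{lemma}\label{mult}
The operators \eqref{A} have the following properties.
\begin{itemize}
\item[\rm(i)] All eigenvalues of $A(s,0)$ and $A(s,1)$ have even multiplicity.
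\item[\rm(ii)] The spectrum of $A(0,t)$, with multiplicities, is symmetric about zero.
\item[\rm(iii)] Modulo four, $\dim\ker A(0,0)\equiv0$ and $\dim\ker A(0,1)\equiv2$.
\end{itemize}
\end{lemma}

\emph{Proof\ }
(i) The multiplicities of $A(s,0)$ are divisible by $\dim\Sigma$. By \eqref{C} and \eqref{Gamma}, the antiunitary operator $J:=\mathrm C\otimes1\otimes\mathrm C$ commutes with $A(s,0)$ and anticommutes with $F$. By \eqref{A1}, both $F$ and $J$ commute with $A(s,1)$. Thus $F$ splits each eigenspace of $A(s,1)$ into two parts, and $J$ interchanges them.

(ii) The chirality operator of $S$ anticommutes with $A(0,t)$.

(iii) The classes $\hat A(M)$ and $\operatorname{ch}(\mathcal E\otimes\mathbb C)$ have components only in degrees divisible by four. Hence the chiral index of $D_{\mathcal E}$ is zero, and $\dim\ker D_{\mathcal E}$ is even. Multiplying by $\dim\Sigma$, we get the first congruence.

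On the subbundle $F=1$ the operator \eqref{A1} with $s=0$ is the Dirac operator twisted by $\mathcal E\otimes f^*\mathcal B$, where $f^*\mathcal B$ carries the projected connection. Its chiral index is
\[
\int_M\hat A(M)\operatorname{ch}(\mathcal E\otimes\mathbb C)\operatorname{ch}(f^*\mathcal B)
=\pm\operatorname{rank}\mathcal E\cdot\deg f.
\]
This number is odd, so the kernel has odd dimension. As shown in (i), the kernel of $A(0,1)$ has twice that dimension.~$\square$

\section{Deformation argument II: exchange of partners}\label{s4}

The spectrum of $A(s,t)$ is discrete and unbounded in both directions. We list it with multiplicities as
\[
\ldots\le\lambda_j(s,t)\le\lambda_{j+1}(s,t)\le\ldots,\qquad j\in\Z,
\]
in such a way that every $\lambda_j$ is continuous on $[0,1]^2$. Locally this is done by counting from a point of the resolvent set. Two local enumerations differ by a locally constant shift, so they can be matched over the square.

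Lemma \ref{mult}(ii) gives $\lambda_j(0,t)=-\lambda_{k-j}(0,t)$ for all $j$, with some integer $k$. If $a$ is large and is not an eigenvalue, then $k$ is the sum of the first and the last index of the eigenvalues in $(-a,a)$. Hence $k$ does not depend on $t$. It is odd because $\dim\ker A(0,0)$ is even. We shift the enumeration so that $k=1$.

\begin{lemma}\label{exchange}
For all $j\in\Z$ and $s\in[0,1]$ we have
\begin{equation}\label{pairs}
\lambda_{2j-1}(s,0)=\lambda_{2j}(s,0),\qquad\lambda_{2j}(s,1)=\lambda_{2j+1}(s,1).
\end{equation}
\end{lemma}

\emph{Proof\ }
Fix $t\in\{0,1\}$, and call an index $j$ a jump if $\lambda_j(s,t)<\lambda_{j+1}(s,t)$. By Lemma \ref{mult}(i), for a given $s$ all jumps have the same parity. A jump survives a small change of $s$, so this parity does not depend on $s$.

Take $s=0$ and write $\dim\ker A(0,t)=2p$. Since $k=1$, the first positive eigenvalue is $\lambda_{p+1}$, so $p$ is a jump. By Lemma \ref{mult}(iii), $p$ is even for $t=0$ and odd for $t=1$. This gives \eqref{pairs}.~$\square$

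\section{Proof of Theorem \ref{thmA}}\label{s5}

Suppose first that $M$ is closed, and write $\lambda_j(t):=\lambda_j(1,t)$. By Rellich's theorem \cite[Theorem VII.3.9]{Ka}, the operators $A(1,t)$ have eigenvalue branches and an orthonormal basis of eigenfunctions which are analytic in $t$. The derivative of a branch is the expectation of $B$ in the corresponding eigenfunction. In particular, only finitely many branches meet a bounded interval. Hence $\lambda_j$ is piecewise analytic, and for almost every $t$ there are orthonormal eigenfunctions $\psi_j$ with
\begin{equation}\label{speed}
|\lambda_j'(t)|=|\langle B\psi_j,\psi_j\rangle|\le\beta\|\one_\Omega\psi_j\|^2\le\beta.
\end{equation}
Formulae \eqref{pairs} and \eqref{speed} show that $\lambda_{j+1}(0)-\lambda_j(0)\le2\beta=n\ell$ for all $j$. Since $A(1,0)=H\otimes1$, this proves (a).

To prove (b), write $I=[E-3\beta,E+3\beta]$ and put $I':=[E-\beta,E+\beta]$. By \eqref{pairs}, the interval $\lambda_j([0,1])$ meets $\lambda_{j+1}([0,1])$ for every $j$, so these intervals cover $\R$. Using \eqref{speed}, we get
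\begin{equation}\label{sweep}
2\beta=|I'|\le\int_0^1\sum_{\lambda_j(t)\in I'}|\lambda_j'(t)|\,dt
\le\beta\int_0^1\sum_{\lambda_j(t)\in I'}\|\one_\Omega\psi_j\|^2\,dt.
\end{equation}
Let $\Pi:=\one_I(H)\otimes1$. If $\lambda_j(t)\in I'$, then the equation $(H\otimes1-\lambda_j)\psi_j=-tB\psi_j$ and \eqref{B} give
\[
2\beta\|(1-\Pi)\psi_j\|\le\beta\|\one_\Omega\psi_j\|.
\]
By the triangle inequality, $\|\one_\Omega\psi_j\|\le2\|\one_\Omega\Pi\psi_j\|$. The last sum in \eqref{sweep} is therefore at most
\[
4\|\one_\Omega\Pi\|_{\mathrm{HS}}^2=4\cdot2^{n/2}\mu_\Omega(I),
\]
where $\mathrm{HS}$ denotes the Hilbert--Schmidt norm. This proves \eqref{local} for closed $M$.

Now let $M$ be noncompact. As $\Omega$ is relatively compact, local elliptic regularity shows that $\one_\Omega(H^2+1)^{-n}$ is Hilbert--Schmidt. So the measure $\mu_\Omega$ is tempered. Given $\eta>0$, we can choose a Schwartz function $\varphi$, with Fourier transform supported in some interval $[-T,T]$, such that
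\[
|\varphi|>1\ \text{ on }I,\qquad\int|\varphi|^2\,d\mu_\Omega<\mu_\Omega(I)+\eta.
\]
Indeed, both conditions are open in the Schwartz topology and are satisfied by a suitable bump function.

Take a compact connected smooth domain containing the $(T+2)$-neighbourhood of $\Omega$, and let $M'$ be its double. It is a closed spin manifold, and $\mathcal E$ doubles to a bundle of the same rank. Choose a smooth metric, connection and potential on $M'$ which agree with the given ones on the $(T+1)$-neighbourhood of $\Omega$. Enlarging the domain if necessary, we may extend $f$ to $M'$ by a constant. This changes neither its degree nor $\ell$ nor $\Omega$. Let $H'$ and $\mu'_\Omega$ be the resulting operator and measure. Finite propagation speed gives $\varphi(H')\one_\Omega=\varphi(H)\one_\Omega$. By the closed case,
\[
2^{-n/2-1}\le\mu'_\Omega(I)\le\|\varphi(H')\one_\Omega\|_{\mathrm{HS}}^2
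=\int|\varphi|^2\,d\mu_\Omega<\mu_\Omega(I)+\eta.
\]
Letting $\eta\to0$, we obtain \eqref{local}.~$\square$

\section{Opening a gap I: a single scatterer}\label{s6}

In Sections \ref{s6}--\ref{s8} we assume that $n\equiv0\pmod4$. The eigenvalue problem for a conformal metric $\rho^2g$ takes the form $D\psi=\lambda\rho\psi$. We shall build $\rho$ from small bumps which act on slowly varying spinors as a multiple of $\gamma$, that is, as a mass. We describe the bumps by the Birman--Schwinger operator, as is customary in the theory of point interactions \cite{AGHH}.

Let $D_0=\sum c(e_j)\partial_j$ be the Euclidean Dirac operator and let
\[
G(x):=-\frac{c(x)}{|\mathbb{S}^{n-1}|\,|x|^n}
\]
be its fundamental solution. For a nonnegative $w\in C_0^\infty(\R^n)$, let $T_w$ be the operator in $L^2(\R^n;\Sigma)$ with kernel $\sqrt{w(x)}\,G(x-y)\sqrt{w(y)}$. It is compact and self-adjoint, and it anticommutes with $\gamma$. Define $U_w:\Sigma\to L^2(\R^n;\Sigma)$ by $U_wv:=\sqrt w\,v$.

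We call $w$ \emph{nonresonant} if $1-T_w$ is invertible. In this case its \emph{response} is the Hermitian matrix
\begin{equation}\label{m}
m(w):=U_w^*(1-T_w)^{-1}U_w.
\end{equation}
Suppose that a unitary matrix $u$ and an orthogonal matrix $O$ satisfy $uc(x)u^{-1}=c(Ox)$. Then $G(Ox)=uG(x)u^{-1}$, and hence
\begin{equation}\label{cov}
m(w\circ O^{-1})=u\,m(w)\,u^{-1}.
\end{equation}
This applies to every monomial $u=c(e_{j_1})\cdots c(e_{j_k})$. It also applies to every $O\in\mathrm{SO}(n)$, with a matrix $u$ that commutes with $\gamma$.

\begin{lemma}\label{chiral}
There is a nonresonant $w$ with $\tr(\gamma\,m(w))\ne0$.
\end{lemma}

\emph{Proof\ }
For small $t>0$ we have $m(tw)=\sum_{k\ge0}t^{k+1}U_w^*T_w^kU_w$. Testing on basis vectors, one sees that $\tr(\gamma\,c(v_1)\cdots c(v_n))$ is a nonzero constant times $\det(v_1,\ldots,v_n)$. So the coefficient of $t^{n+1}$ in $\tr(\gamma\,m(tw))$ is a nonzero constant times
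\begin{equation}\label{pseudo}
\int\frac{\det(x_0-x_1,\ldots,x_{n-1}-x_n)}{|x_0-x_1|^n\cdots|x_{n-1}-x_n|^n}\,
\prod_{j=0}^nw(x_j)\,dx_j.
\end{equation}

Suppose that \eqref{pseudo} vanishes for all $w\ge0$. Take $w=\sum_{j=0}^nt_jw_j$, where $t_j>0$ and the $w_j$ approximate delta functions at the vertices $x_0,\ldots,x_n$ of a nondegenerate simplex, and extract the coefficient of $t_0\cdots t_n$. The determinant is alternating in the vertices, so we get
\begin{equation}\label{paths}
\sum_\sigma\operatorname{sign}\sigma\prod_{j=1}^nz_{\sigma(j-1)\sigma(j)}=0,
\qquad z_{ij}:=|x_i-x_j|^{-n},
\end{equation}
where $\sigma$ runs over the permutations of $\{0,\ldots,n\}$.

The edge lengths of nondegenerate simplices fill an open subset of $\R^{n(n+1)/2}$. Hence \eqref{paths} is a polynomial identity in the variables $z_{ij}=z_{ji}$. But the monomial $z_{01}z_{12}\cdots z_{n-1,n}$ arises from exactly two permutations, the identity and the reversal. Its coefficient is $1+(-1)^{n/2}=2$, a contradiction.~$\square$

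\begin{lemma}\label{mass}
There are a nonresonant $w$ and a number $b>0$ such that
\begin{equation}\label{positive}
\re\langle m(w)v,\gamma v\rangle\ge b|v|^2\qquad\text{for all }v\in\Sigma.
\end{equation}
\end{lemma}

\emph{Proof\ }
Let $\mathcal M$ be the closure of the set of all responses. If $w_1,w_2$ are nonresonant and $w=w_1+w_2(\,\cdot-y)$, then for large $|y|$ the operator $T_w$ differs from the direct sum of the two individual operators by $O(|y|^{1-n})$. So $w$ is nonresonant, and $m(w)\to m(w_1)+m(w_2)$ as $|y|\to\infty$. Thus $\mathcal M$ is closed under addition.

We claim that $\mathcal M$ contains all real scalars. Let $w\ne0$ be radial. By \eqref{cov}, $m(tw)$ commutes with every $c(e_j)$, so it is a scalar. This scalar equals
\[
a(t)=\int\frac t{1-t\tau}\,d\nu(\tau),
\]
where $\nu$ is the spectral measure of $T_w$ for the vector $U_wv$, and $v$ is a unit spinor with $\gamma v=v$. The measure $\nu$ is even, because $\gamma$ anticommutes with $T_w$. It is not concentrated at zero: otherwise $G*(wv)$ would vanish on the open set $\{w>0\}$, whereas $D_0(G*(wv))=wv$.

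Let $\tau_1>0$ be the largest atom of $\nu$. The function $a$ takes all positive values on $(0,1/\tau_1)$ and tends to $-\infty$ as $t\downarrow1/\tau_1$. The resonant values of $t$ form a discrete set. So $\mathcal M$ contains all positive scalars, as well as negative scalars of arbitrarily large modulus. The claim follows by addition.

Now take a response $m$ from Lemma \ref{chiral} and sum $umu^{-1}$ over the $2^{n-1}$ monomials $u=c(e_{j_1})\cdots c(e_{j_k})$ with $k$ even and $j_1<\ldots<j_k$. By \eqref{cov} the sum lies in $\mathcal M$. It commutes with the even Clifford algebra, so it has the form $a_0+b_0\gamma$ with real $a_0,b_0$. Here
\[
2^{n/2}b_0=2^{n-1}\tr(\gamma m)\ne0.
\]
Adding the scalar $-a_0$ and conjugating by $c(e_1)$ if necessary, we find that $|b_0|\gamma\in\mathcal M$. Any response sufficiently close to this matrix satisfies \eqref{positive} with $b=|b_0|/2$.~$\square$

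\section{Opening a gap II: many scatterers}\label{s7}

Fix $w$ as in Lemma \ref{mass}. By a \emph{net} we mean a set $X\subset\R^n$ whose points are at distance at least $1/2$ from each other and such that the closed balls $B(x,2)$, $x\in X$, cover $\R^n$. Given a net and rotations $O_x\in\mathrm{SO}(n)$, put
\begin{equation}\label{W}
W:=\sum_{x\in X}W_x,\qquad W_x(y):=\epsilon^{-1}w\bigl(\epsilon^{-1}O_x^{-1}(y-x)\bigr).
\end{equation}
We always take $\epsilon$ so small that $W_x$ is supported in $B(x,1/8)$.

\begin{lemma}\label{flat}
There are $\epsilon>0$ and $C_0>0$ such that, for all nets and all rotations,
\begin{equation}\label{coercive}
\|\psi\|_{H^1}\le C_0\|(D_0-W)\psi\|,\qquad\psi\in H^1(\R^n;\Sigma).
\end{equation}
\end{lemma}

\emph{Proof\ }
All constants below are independent of the net and the rotations. Only those denoted by $C_\epsilon$ depend on $\epsilon$.

Let $\phi\in L^2$ have Fourier transform supported in $\{|\xi|\le\kappa\}$, $\kappa\le1$. The balls $B(x,2)$ have bounded overlap, so the Sobolev embedding theorem gives
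\begin{equation}\label{sample1}
\sum_{x\in X}|\phi(x)|^2\le C\|\phi\|^2,\qquad
\sum_{x\in X}\sup_{B(x,2)}|\nabla\phi|^2\le C\kappa^2\|\phi\|^2.
\end{equation}
These balls cover $\R^n$, hence $\|\phi\|^2\le C\sum_x|\phi(x)|^2+C\kappa^2\|\phi\|^2$. We fix $\kappa$ so small that
\begin{equation}\label{sample2}
\|\phi\|^2\le C\sum_{x\in X}|\phi(x)|^2.
\end{equation}

Choose a real function $\chi\in C_0^\infty(\{|\xi|<\kappa\})$ equal to one near zero, and put
\[
P:=\chi(-i\nabla),\qquad R:=(1-P)D_0^{-1}.
\]
The operator $R$ is bounded. Its convolution kernel differs from $G$ by a bounded function, because $\chi(\xi)/|\xi|$ is integrable. This kernel also decays rapidly at infinity, because the symbol of $R$ is smooth and of order $-1$.

Let $\mathcal T:=\sum_xT_{W_x}$ and $\mathcal K:=\sqrt W\,R\sqrt W$. Since $\int W_x=\epsilon^{n-1}\int w$, the block of $\mathcal K-\mathcal T$ connecting the supports of $W_x$ and $W_y$ has norm at most $C\epsilon^{n-1}(1+|x-y|)^{-n-1}$. By Schur's test, $\|\mathcal K-\mathcal T\|=O(\epsilon^{n-1})$. Each $T_{W_x}$ is unitarily equivalent to $T_w$, by translation, rotation and scaling. Hence $(1-\mathcal T)^{-1}$ is bounded uniformly in $\epsilon$, and for small $\epsilon$
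\begin{equation}\label{inverse}
(1-\mathcal K)^{-1}=(1-\mathcal T)^{-1}+O(\epsilon^{n-1}).
\end{equation}
Scaling, \eqref{cov} and \eqref{positive} also give
\begin{equation}\label{scaled}
\re\langle m(W_x)v,\gamma v\rangle\ge b\,\epsilon^{n-1}|v|^2.
\end{equation}

Now take $\psi\in H^1$ and put $h:=(D_0-W)\psi$, $\phi:=P\psi$. Then
\begin{equation}\label{recover}
\psi=\phi+R(W\psi+h),\qquad
\sqrt W\psi=(1-\mathcal K)^{-1}\bigl(\sqrt W\phi+\sqrt WRh\bigr).
\end{equation}
Let $\Phi:=\sum_x\sqrt{W_x}\,\phi(x)$. By \eqref{sample1},
\[
\|\Phi\|\le C\epsilon^{(n-1)/2}\|\phi\|,\qquad
\|\sqrt W\phi-\Phi\|\le C\epsilon^{(n+1)/2}\|\phi\|.
\]
By \eqref{m},
\[
\langle(1-\mathcal T)^{-1}\Phi,\gamma\Phi\rangle=\sum_{x\in X}\langle m(W_x)\phi(x),\gamma\phi(x)\rangle.
\]
Pairing the second equation in \eqref{recover} with $\gamma\sqrt W\phi$ and using \eqref{inverse} and \eqref{scaled}, we obtain
\begin{equation}\label{lower}
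\re\langle W\psi,\gamma\phi\rangle\ge b\,\epsilon^{n-1}\sum_{x\in X}|\phi(x)|^2
-C\epsilon^n\|\phi\|^2-C_\epsilon\|h\|\,\|\phi\|.
\end{equation}

On the other hand, $\gamma$ anticommutes with $D_0$, and $P$ commutes with both. So $P\gamma D_0$ is skew-adjoint and $\re\langle D_0\psi,\gamma\phi\rangle=0$. The left-hand side of \eqref{lower} therefore equals $-\re\langle h,\gamma\phi\rangle$.

By \eqref{sample2} we can fix $\epsilon$ so small that the first term on the right of \eqref{lower} is at least twice the modulus of the second. Then $\|\phi\|\le C_\epsilon\|h\|$. Formulae \eqref{recover} now bound $\|\sqrt W\psi\|$ and $\|\psi\|$ by $C_\epsilon\|h\|$. Finally, $\|\nabla\psi\|=\|D_0\psi\|=\|W\psi+h\|$, which gives \eqref{coercive}.~$\square$

\section{Proof of Theorem \ref{thmB}}\label{s8}

Fix $\epsilon$ and $C_0$ as in Lemma \ref{flat}. They depend only on $n$. For large $N$ put $g_N:=N^2g$ and denote the corresponding Dirac operator by $D_N$. Choose a maximal 1-separated subset $Y$ of $(M,g_N)$ and an oriented orthonormal frame at each $y\in Y$. Using these frames, define
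\[
W_N:=\sum_{y\in Y}\epsilon^{-1}w\bigl(\epsilon^{-1}\exp_y^{-1}(\,\cdot\,)\bigr).
\]
The summands have disjoint supports, so $0\le W_N\le\epsilon^{-1}\max w$.

Fix $L\ge10$ and use oriented normal coordinates on a ball $B(p,3L)$. As $N\to\infty$, the metric tends to the Euclidean one in $C^1$. The transition maps to the normal coordinates centred at points of $Y\cap B(p,2L)$ differ from orientation-preserving rigid motions by $o(1)$. Both statements are uniform in $p$.

For large $N$ the points of $Y\cap B(p,2L)$, read in our coordinates, are $1/2$-separated, and every point of $B(0,3L/2)$ is within distance two of one of them. We complete them to a net by adding points outside $B(0,3L/2)$. It follows that on $B(0,L)$ the function $W_N$ differs uniformly by $o(1)$ from a function of the form \eqref{W}. In a radially parallel frame the coefficients of $D_N-D_0$ are also $o(1)$. Lemma \ref{flat} therefore gives, for large $N$,
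\begin{equation}\label{balls}
\|\psi\|\le2C_0\|(D_N-W_N)\psi\|
\end{equation}
for every smooth $\psi$ supported in a ball of radius $L$. Such balls lift isometrically, so \eqref{balls} holds on every covering as well.

For large $N$ there is a partition of unity $\sum\chi_\alpha^2=1$, subordinate to balls of radius $L$, with $\sum|d\chi_\alpha|^2\le C_1L^{-2}$ and $C_1$ depending only on $n$. It lifts to every covering. Applying \eqref{balls} to $\chi_\alpha\psi$ and summing the squares, we get
\[
\|\psi\|^2\le8C_0^2\bigl(\|(D_N-W_N)\psi\|^2+C_1L^{-2}\|\psi\|^2\bigr)
\]
for all smooth compactly supported $\psi$. We choose $L$ at the outset so that $L^2\ge16C_0^2C_1$. Then $\|\psi\|\le4C_0\|(D_N-W_N)\psi\|$.

Put
\[
\rho_-:=\frac1{16C_0},\qquad\rho_+:=\rho_-+\epsilon^{-1}\max w,\qquad
\rho:=W_N+\rho_-,\qquad\delta:=\frac{\rho_-}{\rho_+}.
\]
For $|\lambda-1|\le\delta$ we have $|\lambda\rho-W_N|\le1/(8C_0)$, and so
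\begin{equation}\label{final}
\|\psi\|\le8C_0\|(D_N-\lambda\rho)\psi\|.
\end{equation}

Let $\tilde g:=\rho^2g_N$. By conformal covariance \cite{Hi}, its Dirac operator is $\rho^{-(n+1)/2}D_N\rho^{(n-1)/2}$. Multiplication by $\rho^{n/2}$ makes this operator unitarily equivalent to $\rho^{-1/2}D_N\rho^{-1/2}$ acting in $L^2(g_N)$. By \eqref{final},
\[
\|\psi\|\le8C_0\rho_+\bigl\|(\rho^{-1/2}D_N\rho^{-1/2}-\lambda)\psi\bigr\|.
\]
The operator is essentially self-adjoint, so $\lambda$ is not in its spectrum, on $M$ or on any covering. Finally, \eqref{bilip} holds with $N=r/\rho_-$ and $K=(\rho_+/\rho_-)^2$.~$\square$

\section{Periodic metrics and the density of states}\label{s9}

Fix a smooth map $f_1:\R^n\to\mathbb{S}^n$ of degree one which is constant outside a compact subset of the open unit ball. Put $f_r(x):=f_1(x/r)$.

\begin{corollary}\label{whole}
Let $n\equiv2\pmod4$ and let $g$ be a smooth metric on $\R^n$ bounded below by a positive multiple of the Euclidean metric. Then the spectrum of every operator \eqref{H} is $\R$. In particular, this holds on every Cartan--Hadamard manifold of dimension $n$.
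\end{corollary}

\emph{Proof\ }
The metric is complete, and $f_r$ is admissible with $\ell=O(1/r)$. By Theorem \ref{thmA}(b), every interval of positive length meets the spectrum. The metric of a Cartan--Hadamard manifold dominates the Euclidean one in global normal coordinates.~$\square$

\begin{corollary}
Let $n\ge2$. The Dirac operator of every smooth periodic metric on $\R^n$ has spectrum $\R$ if and only if $n$ is not divisible by four. If $n$ is divisible by four, a gap occurs for some conformally flat periodic metric.
\end{corollary}

\emph{Proof\ }
For $n\equiv2\pmod4$ use Corollary \ref{whole}. For $n\equiv0\pmod4$ apply Theorem \ref{thmB} to a flat torus. The odd case is known: one applies the Vafa--Witten gap estimate to the tori $\R^n/N\Z^n$, whose spectra lie in that of the periodic operator, and lets $N\to\infty$.~$\square$

\begin{corollary}
Let $n\equiv2\pmod4$. The following estimates hold with positive constants $a$ and $\Lambda$ depending only on $(M,g)$.
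\begin{itemize}
\item[\rm(a)] If $M$ is closed, then every closed bounded interval $I$ with $|I|\ge\Lambda$ contains at least $a|I|^n$ eigenvalues of $H$, counted with multiplicities.
\item[\rm(b)] If $M=\R^n$ and $H$ is $\Z^n$-periodic, then $\mu_{[0,1]^n}(I)\ge a|I|^n$ for every closed interval $I$ with $0<|I|\le1$.
\end{itemize}
\end{corollary}

\emph{Proof\ }
In both cases take $r=C/|I|$, with $C$ so large that the maps used below satisfy $3n\ell\le|I|$.

In case (a) the radius $r$ is small, and $M$ contains at least a constant times $r^{-n}$ disjoint geodesic balls of radius $r$. Transplant $f_r$ to each ball by normal coordinates and add up the inequalities \eqref{local}.

In case (b) the ball of radius $r$ is covered by $O(r^n)$ period cells, all of which have the same density of states. It remains to apply \eqref{local} to $f_r$.~$\square$

\medskip

The exponent in (b) cannot be lowered, as the Euclidean Dirac operator near zero energy shows.

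\begin{thebibliography}{99}

\bibitem{AGHH} S.~Albeverio, F.~Gesztesy, R.~H{\o}egh-Krohn and H.~Holden, \emph{Solvable models in quantum mechanics}, Springer, 1988.

\bibitem{At} M.~F.~Atiyah, Eigenvalues of the Dirac operator, in: \emph{Arbeitstagung Bonn 1984}, Lecture Notes in Math. \textbf{1111}, Springer, 1985, 251--260.

\bibitem{Bar} C.~B\"ar, Dirac eigenvalues and the hyperspherical radius, arXiv:2407.21704.

\bibitem{Baum} H.~Baum, An upper bound for the first eigenvalue of the Dirac operator on compact spin manifolds, \emph{Math. Z.} \textbf{206} (1991), 409--422.

\bibitem{CP} R.~Camporesi and E.~Pedon, The continuous spectrum of the Dirac operator on noncompact Riemannian symmetric spaces of rank one, \emph{Proc. Amer. Math. Soc.} \textbf{130} (2002), 507--516.

\bibitem{CG} N.~Charalambous and N.~Gro{\ss}e, On the $L^p$ spectrum of the Dirac operator, arXiv:2110.07295.

\bibitem{Ch} P.~R.~Chernoff, Essential self-adjointness of powers of generators of hyperbolic equations, \emph{J. Funct. Anal.} \textbf{12} (1973), 401--414.

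\bibitem{DS} G.~De Nittis and H.~Schulz-Baldes, Spectral flows associated to flux tubes, \emph{Ann. Henri Poincar\'e} \textbf{17} (2016), 1--35.

\bibitem{FK} L.~Fu and C.~L.~Kane, Time reversal polarization and a $Z_2$ adiabatic spin pump, \emph{Phys. Rev. B} \textbf{74} (2006), 195312.

\bibitem{Go} S.~Goette, Vafa--Witten estimates for compact symmetric spaces, arXiv:math/0605269.

\bibitem{GT} K.~Gomi and G.~C.~Thiang, `Real' gerbes and Dirac cones of topological insulators, arXiv:2103.05350.

\bibitem{Gr} M.~Gromov, Positive curvature, macroscopic dimension, spectral gaps and higher signatures, in: \emph{Functional analysis on the eve of the 21st century}, Vol.~II, Progr. Math. \textbf{132}, Birkh\"auser, 1996, 1--213.

\bibitem{He} M.~Herzlich, Extremality for the Vafa--Witten bound on the sphere, \emph{Geom. Funct. Anal.} \textbf{15} (2005), 1153--1161.

\bibitem{Hi} N.~Hitchin, Harmonic spinors, \emph{Adv. Math.} \textbf{14} (1974), 1--55.

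\bibitem{Ka} T.~Kato, \emph{Perturbation theory for linear operators}, 2nd edition, Springer, 1976.

\bibitem{LM} H.~B.~Lawson and M.-L.~Michelsohn, \emph{Spin geometry}, Princeton University Press, 1989.

\bibitem{NKR} K.~Nomura, M.~Koshino and S.~Ryu, Topological delocalization of two-dimensional massless Dirac fermions, \emph{Phys. Rev. Lett.} \textbf{99} (2007), 146806.

\bibitem{Roe} J.~Roe, Coarse cohomology and index theory on complete Riemannian manifolds, \emph{Mem. Amer. Math. Soc.} \textbf{104} (1993), no.~497.

\bibitem{VW} C.~Vafa and E.~Witten, Eigenvalue inequalities for fermions in gauge theories, \emph{Comm. Math. Phys.} \textbf{95} (1984), 257--276.

\end{thebibliography}

\end{document}
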